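# Regularity of Perron solutions of the one-phase Bernoulli problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the solutions of the one-phase Bernoulli problem produced by Perron's method have regular free boundaries outside a set of codimension seven. Caffarelli's minimal solution and the largest subsolution are classical in dimensions $n\le 6$. The smallest supersolution may also have points where two regular sheets touch. We show that Perron solutions are limits of stable solutions, and we prove a Schoen–Simon type theorem for such limits in every dimension.

## 1. Introduction

Let $U\subset\mathbb R^n$, $n\ge2$, be open and connected. We study continuous $u\ge0$ solving
$$\Delta u=0\ \text{ in }\Omega(u)=\{u>0\},\qquad |\nabla u|=Q\ \text{ on }F(u)=\partial\Omega(u)\cap U .$$
We fix $\Lambda\ge2$ and consider Lipschitz coefficients with
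$$\Lambda^{-1}\le Q\le\Lambda,\qquad |\nabla Q|\le\Lambda.\tag{1}$$

Sub- and supersolutions are continuous, nonnegative, and understood in the viscosity sense.

- $u$ is a *supersolution* if, whenever $\varphi\in C^2$ touches $u$ from below at $x$, either $\Delta\varphi(x)\le0$, or $\varphi(x)=0$ and $|\nabla\varphi(x)|\le Q(x)$.
- $u$ is a *subsolution* if, whenever $\varphi\in C^2$ touches $u$ from above in $\overline{\Omega(u)}$ at $x$, either $\Delta\varphi(x)\ge0$, or $\varphi(x)=0$ and $|\nabla\varphi(x)|\ge Q(x)$.

We write $u\prec w$ if $u<w$ on $\overline{\Omega(u)}$, the closure being taken in the domain under consideration.

### Perron solutions

The Dirichlet problem can have many solutions, and those selected by Perron's method need not minimize the energy
$$J(u)=\int|\nabla u|^2+Q^2\mathbf 1_{\{u>0\}}.$$
There are three standard constructions. Let $U$ be bounded and $g\in C^2(U)\cap C(\overline U)$.

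**The largest subsolution.** Suppose $\Delta g<0$ on $\{g\ge0\}$ and $|\nabla g|<Q$ on $\{g=0\}$. Take the supremum of all subsolutions below $g_+$.

**The smallest supersolution.** Suppose $\Delta g>0$ on $\{g\ge0\}$ and $|\nabla g|>Q$ on $\{g=0\}$. Take the infimum of all supersolutions above $g_+$.

In [AFS] competitors must also be continuous on $\overline U$. This gives the same solutions: the extremal solution there equals $g_+$ on $\partial U$, so its maximum (respectively minimum) with one of our competitors is continuous on $\overline U$.

**Caffarelli's minimal solution** ([C], [CS, Ch. 6]). This is the infimum $u$ of the family $\mathcal F$ of admissible supersolutions above a fixed nonnegative strict minorant. We use only the following facts about it.

- Each $w\in\mathcal F$ is a supersolution. At each $x_0\in F(w)$, either $w=o(|x-x_0|)$, or $\{w=0\}$ contains a ball tangent at $x_0$ and $w\le\alpha((x-x_0)\cdot\nu)_++o(|x-x_0|)$ with $\alpha<Q(x_0)$.
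- $u$ is a solution and grows linearly from $F(u)$. Where $\{u=0\}$ contains a ball tangent at $x_0\in F(u)$, its asymptotic slope is at least $Q(x_0)$.

### Previous results

Caffarelli [C] proved that the free boundary of his solution is regular outside a set of $\mathcal H^{n-1}$-measure zero. A conjecture of Jerison and Kamburov, recorded in [AFS, Remark 1.3], asserts that this solution is classical when $n=2$.

Orcan-Ekmekci [O] proved nondegeneracy of the largest subsolution for $n=2$. It was not known for $n\ge3$; see [AFS, §2.2].

Abedin, Feldman and Stinson [AFS] recently proved that the first two solutions are stationary for inner variations. For $n=2$ they deduced that the largest subsolution is classical, and that the smallest supersolution with positive boundary data has only half-plane and wedge blow-ups.

For *classical stable* solutions with $Q\equiv1$, nondegeneracy is due to Kamburov and Wang [KW]. Curvature estimates were proved for $n=3$ in [CFFS], for $n=4$ in [FS], and for $n=5,6$ in [LZ].

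### New results

Call $x_0\in F(u)$ *simple* if, near $x_0$ and in suitable coordinates, $\Omega(u)=\{x_n>f^+(x')\}$. Call it *double* if
$$\Omega(u)=\{x_n>f^+(x')\}\cup\{x_n<f^-(x')\},\qquad f^-\le f^+,$$
and both graphs pass through $x_0$. In both cases we require that $f^\pm\in C^{1,\gamma}$ for some $\gamma>0$, that $u$ is $C^{1,\gamma}$ up to each graph from its positive side, and that $|\nabla u|=Q$ there. If $Q$ is smooth, so are the graphs, and $u$ is smooth up to them [KN]. Let $\operatorname{Sing}(u)$ be the set of remaining free boundary points.

**Theorem 1.** *Let $u$ be any of the three Perron solutions, with $Q$ satisfying (1).*

*(a) $\sup_{B_r(x)}u\ge c(n,\Lambda)\,r$ whenever $x\in F(u)$, $r\le1$ and $B_r(x)\subset U$.*

*(b) $\operatorname{Sing}(u)$ is relatively closed. It is empty if $n\le6$, discrete if $n=7$, and of Hausdorff dimension at most $n-7$ if $n\ge8$.*

*(c) The largest subsolution and Caffarelli's minimal solution have no double points. In particular, they are classical when $n\le6$.*

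This proves the Jerison–Kamburov conjecture and extends it through dimension six. Double points do occur for the smallest supersolution [AFS, Figure 1].

To describe the two main steps, let $Q$ be smooth and let $u$ be a solution in an open set $D$. Write $\Gamma$ for the set of simple points and $\Sigma=F(u)\setminus\Gamma$. On $\Gamma$ put $\nu=\nabla u/Q$ and $H=(Q_\nu-u_{\nu\nu})/Q$. We write $u\in\mathcal S(D,Q)$ if $\mathcal H^{n-2}(\Sigma)=0$ and $u$ is stable:
$$\mathcal I_u(\phi):=\int_{\Omega(u)}|\nabla\phi|^2-\int_\Gamma H\phi^2\ge0\qquad\text{for all }\phi\in C_c^\infty(D\setminus\Sigma).$$

An *approximating sequence* for $(u,Q)$ in $U$ is a sequence $u_j\in\mathcal S(D_j,Q_j)$ such that the smooth coefficients $Q_j$ satisfy (1), each compact subset of $U$ lies in $D_j$ for large $j$, and $u_j\to u$, $Q_j\to Q$ locally uniformly. If one exists, we write $u\in\overline{\mathcal S}(U,Q)$.

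**Theorem 2.** *In every dimension, each $u\in\overline{\mathcal S}(U,Q)$ is a viscosity solution satisfying (a) and (b).*

The bound $n-7$ here is attained by the De Silva–Jerison cone [DJ] and its cylindrical extensions.

**Theorem 3.** *Let $\underline u\prec\overline u$ be a subsolution and a supersolution in $U$. Let $D\Subset U$ be a smooth connected domain, and let $Q_\delta$ be the mollification of $Q$ at scale $\delta$. For all small $\delta$ there is $v\in\mathcal S(D,Q_\delta)$ with $\underline u\prec v\le\overline u$ in $D$.*

### Method

We build on two ideas from Kamburov [K]. The first is that the measure $\Delta u$ controls the interface, so that an $L^1$ Sobolev inequality drives a superlinear iteration. The second is that nondegeneracy lets the second *inner* variation pass to the limit.

In [K] a density hypothesis on the zero set excludes the wedge $|x_n|$. That hypothesis can fail here. We instead run the iteration on the function
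$$\big(|\nabla'u|^2+a^2(1-|\nabla u|^2)^2\big)^{1/2}\qquad(\text{written for }Q\equiv1).$$
For small $a$ it is a strict subsolution of the linearized problem in every dimension.

Iterating on a tilt function follows Bellettini's proof [B] of the Schoen–Simon theorem [SS]. Testing stability with norms of Jacobi fields goes back to [SZ]; see also [FS]. A tilt adapted to a boundary condition appears for capillary hypersurfaces in [WZ]. Theorem 3 uses Caffarelli's sup-convolutions and, as in [AFS], an obstacle problem for $J$. We do not use the results of [KW, CFFS, FS, LZ].

## 2. Preliminaries

We quote five results.

**(R1)** [CS, Lemma 11.19] A solution in $B_{2r}(x)$ satisfies $|\nabla u|\le C(n)(\Lambda+u(x)/r)$ in $B_r(x)$.

**(R2)** [CS, Lemma 11.17] Let $u\ge0$ be Lipschitz and harmonic in $\Omega(u)$. Suppose $\{u=0\}$ contains a ball tangent at $x_0\in F(u)$, with outer normal $\nu$. Then $u=\alpha((x-x_0)\cdot\nu)_++o(|x-x_0|)$ for some $\alpha\ge0$.

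**(R3)** [D] Let $u$ be a solution in $B_1$ with $(x_n-\varepsilon)_+\le u\le(x_n+\varepsilon)_+$ and $\|Q-1\|_{C^{0,1}}\le\varepsilon\le\varepsilon(n)$. Then in $B_{1/4}$ the free boundary is a graph over $x'$ consisting of simple points, with dimensional $C^{1,\gamma}$ bounds for the graph and for $u|_{\overline{\Omega(u)}}$.

**(R4)** [AC, W] If $Q$ is smooth, a minimizer of $J$ has $\mathcal H^{n-2}(\Sigma)=0$.

**(R5)** Let $2\le m\le6$ and $Q\equiv1$. A nonzero one-homogeneous solution in $\mathbb R^m$ that is stable in $\mathbb R^m\setminus\{0\}$, and has only simple points there, equals $(x\cdot e)_+$ for a unit vector $e$.

Result (R5) is due to [CJK, JS] for $m\le4$. For $m=5,6$ it is due to the preprint [OAI]; see [F, Theorem 3 and Remark 4] for this formulation. Using only [CJK, JS], our proofs give the same theorems with critical dimension $5$ in place of $7$.

By (R1) and a diagonal argument, locally bounded sequences in $\overline{\mathcal S}(U,Q)$ subconverge locally uniformly within this class.

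**Cutoffs.** If $K$ is compact and $\mathcal H^{n-2}(K)=0$, there are smooth functions $0\le\chi_i\le1$ vanishing near $K$, with $\chi_i\to1$ off $K$ and $\nabla\chi_i\to0$ in $L^1$ and $L^2$. We use these to remove $\Sigma$.

**Variations.** Let $Q$ be smooth. Let $u$ be locally Lipschitz and harmonic in $\Omega=\Omega(u)$, with $\mathcal H^{n-2}(\Sigma)=0$. The divergence theorem and the cutoffs give
$$\int_\Omega(|\nabla u|^2+Q^2)\operatorname{div}X-2\nabla u\cdot DX\,\nabla u+X\cdot\nabla Q^2=0\tag{2}$$
for all $X\in C_c^\infty(D;\mathbb R^n)$.

Now let $X$ be supported away from $\Sigma$, with flow $\Phi_t$, and let $\zeta\in C_c^\infty(\Omega)$. Put $u_t=(u+t\zeta)\circ\Phi_t^{-1}$ and $\phi=\zeta-X\cdot\nabla u$. Then
$$\frac{d}{dt}J(u_t)=-2\int_{\Omega(u_t)}\dot u_t\,\Delta u_t+\int_{\Phi_t(\Gamma)}(Q^2-|\nabla u_t|^2)\frac{\dot u_t}{|\nabla u_t|}.$$
At $t=0$ the factors $\Delta u_t$ and $Q^2-|\nabla u_t|^2$ vanish. Their derivatives along the flow are $\Delta\phi$ and $-2Q(\phi_\nu+H\phi)$. Hence
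$$\frac{d^2}{dt^2}\Big|_{t=0}J(u_t)=2\,\mathcal I_u(\phi).\tag{3}$$
Every $\phi\in C_c^\infty(D\setminus\Sigma)$ has this form on $\overline\Omega$: choose $X=-\phi\nabla u/|\nabla u|^2$ near $\Gamma$.

When $\zeta=0$, changing variables as in [K, Appendix A] gives a second expression:
$$2\,\mathcal I_u(X\cdot\nabla u)=\int B_X(\nabla u,\nabla u)+\int_\Omega\operatorname{div}\big(X\operatorname{div}(Q^2X)\big).\tag{4}$$
Here $B_X$ is a smooth, compactly supported field of quadratic forms depending only on $X$.

## 3. An ε-regularity theorem for the gradient

For $p=(p',p_n)\in\mathbb R^n$ define
$$G_0(p)=|p|,\qquad G_1(p)=\big(|p'|^2+a^2(1-|p|^2)^2\big)^{1/2},\qquad a^2=\frac1{25n}.$$
Note that $G_1$ vanishes exactly at $\pm e_n$.

**Lemma 4.** *Let $G\in\{G_0,G_1\}$, $G(p)>0$ and $\kappa=a^2/10$.*

*(i) If $|p|=1$, then $p\cdot DG(p)=G(p)$.*

*(ii) $G(p)\operatorname{tr}(D^2G(p)A^2)\ge\kappa|A|^2$ for every symmetric trace-free matrix $A$.*

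*Proof.* Part (i) is immediate. For $G_0$, the left side of (ii) is $|A|^2-|Ap|^2/|p|^2$, which is at least $|A|^2/n$.

For $G_1$, rotate so that $p=\rho e_1+p_ne_n$, and put $s=1-|p|^2$. We have $G=|Y|$ with $Y=(p',as)$. If $\pi$ is the projection onto $Y^\perp$, then
$$G\operatorname{tr}(D^2G\,A^2)=|\pi\,DY A|^2-2a^2s|A|^2 .$$
An orthonormal basis of $Y^\perp$ consists of $e_2,\dots,e_{n-1}$ and $(as\,e_1-\rho e_n)/G$. Set
$$S=\sum_{i=2}^{n-1}|Ae_i|^2,\qquad b=(s+2\rho^2)e_1+2\rho p_ne_n .$$
Then $|b|^2=s^2+4\rho^2>0$. With $e=b/|b|$ we obtain
$$G\operatorname{tr}(D^2G\,A^2)=S+a^2R\,|Ae|^2-2a^2s|A|^2,\qquad R=\frac{|b|^2}{G^2}=4+\frac{(1-4a^2)s^2}{G^2}.\tag{5}$$

If $s>0$, then $s\le 1$ and $G^2\le|p|^2+s=1$, so $R\ge4+s^2/2\ge9s/2$. Thus in all cases $R_0=\min(R,9/2)$ satisfies
$$4\le R_0\le\tfrac92,\qquad 2s\le\tfrac49R_0 .$$

Let $f\perp e$ be a unit vector in the span of $e_1,e_n$. Since $A$ is trace-free, $A_{ff}^2\le\frac98A_{ee}^2+9(n-2)S$. Therefore
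$$|A|^2\le A_{ee}^2+2A_{ef}^2+A_{ff}^2+2S\le\tfrac{17}8|Ae|^2+9nS,$$
and so $|Ae|^2\ge\frac8{17}|A|^2-5nS$. It follows that (5) is at least
$$(1-5na^2R_0)S+a^2R_0\big(\tfrac8{17}-\tfrac49\big)|A|^2\ge\tfrac{16}{153}a^2|A|^2\ge\kappa|A|^2.\qquad\square$$

**Proposition 5.** *Let $u\in\mathcal S(B_1,Q)$ with $|\nabla u|\le L$. Put $\Omega=\Omega(u)$ and $P=\nabla u/Q$. Then*
$$\int_{\Omega\cap B_{3/4}}|D^2u|^2\le C(n,\Lambda,L).\tag{6}$$
*Moreover, for each $\sigma>0$ there is $\varepsilon(n,\Lambda,L,\sigma)>0$ such that, for $G\in\{G_0,G_1\}$,*
$$\int_{\Omega}G(P)\le\varepsilon\quad\Longrightarrow\quad G(P)\le\sigma\ \text{ in }\Omega\cap B_{1/2}.$$

*Proof.* Constants $C$ and terms $O(1)$ depend only on $n,\Lambda,L$.

*Step 1: a Sobolev inequality on $\Omega$.* Let $f\ge0$ be bounded, locally Lipschitz on $\Omega\cup\Gamma$, and zero near $\partial B_1$, with $\nabla f\in L^1(\Omega)$. We claim that
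$$\int_\Gamma Qf=-\int_\Omega\nabla u\cdot\nabla f,\qquad\int_\Gamma f+\|f\|_{L^{n/(n-1)}(\Omega)}\le C\int_\Omega|\nabla f|.\tag{7}$$
If $f$ vanishes near $\Sigma$, the identity is the divergence theorem. It bounds $\int_\Gamma f$, and hence the total variation of $f\mathbf 1_\Omega$, by $C\int_\Omega|\nabla f|$. The BV Sobolev inequality in $\mathbb R^n$ completes the estimate. The cutoffs give the general case.

*Step 2: a Caccioppoli inequality.* Put
$$q(p)=\tfrac12(1+|p|^2),\qquad\Psi=G-kq,\qquad\psi=\Psi(P)_+,\qquad A=D^2u/Q .$$
Here $0<k\le k_0$, where $k_0\le1$ is chosen so that $k_0G(p)\le\kappa/2$ for $|p|\le\Lambda L$. The function $q$ also satisfies Lemma 4(i), and therefore so does $\Psi$.

On $\{\psi>0\}$ consider the smooth field $Z=A\,D\Psi(P)$. We have
$$\partial_jP_i=A_{ij}-P_iQ_j/Q,\qquad\sum_j\partial_jA_{ij}=-\sum_jA_{ij}Q_j/Q,$$
and also $|D\Psi|\le C$ and $|D^2\Psi|\le C/G$. By Lemma 4(ii),
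$$\nabla\psi=Z+O(1),\qquad\operatorname{div}Z\ge\frac{\frac\kappa2|A|^2-C|A|}{G(P)}.$$
On $\Gamma$ we have $P=\nu$. Differentiating $|\nabla u|=Q$ tangentially gives $A\nu=-H\nu+\nabla Q/Q$. Hence
$$Z\cdot\nu=-H\psi+O(1)\qquad\text{on }\Gamma\cap\{\psi>0\}.$$

Let $\eta\in C_c^\infty(B_1\setminus\Sigma)$. By approximation, stability applies to the Lipschitz function $\psi\eta$. Write
$$|\nabla(\psi\eta)|^2=\psi^2|\nabla\eta|^2+\nabla\psi\cdot\nabla(\psi\eta^2),$$
replace $\nabla\psi$ by $Z+O(1)$, and integrate by parts, recalling that $\nu$ is the inner normal. The terms containing $H$ cancel, leaving
$$0\le\mathcal I_u(\psi\eta)\le\int_\Omega\psi^2|\nabla\eta|^2-\int_\Omega\psi\eta^2\operatorname{div}Z+C\int_\Omega|\nabla(\psi\eta^2)|+C\int_\Gamma\psi\eta^2 .$$
Using (7), $\psi\le G(P)\le C$ and $|\nabla\psi|\le C(1+|A|)$, we get
$$\int_{\{\psi>0\}}\frac{\psi}{G(P)}|A|^2\eta^2\le C\int_{\{\psi>0\}}\big(|\nabla\eta|^2+\eta^2+|A|\eta^2\big).\tag{8}$$

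Take $G=G_0$ and let $k\downarrow0$. Since $A=0$ a.e. on $\{P=0\}$, absorbing the last term gives
$$\int_\Omega|A|^2\eta^2\le C\int(|\nabla\eta|^2+\eta^2).$$
The cutoffs now yield (6), and extend (8) to all $\eta\in C_c^\infty(B_1)$.

*Step 3: iteration.* Put $t=G(P)/q(P)$ and
$$E(k,r)=\Omega\cap B_r\cap\{t>k\},\qquad M(k,r)=\int_{E(k,r)}(1+|A|).$$
Let $0<k<k'\le k_0$ and $\frac12\le r'<r\le\frac34$, and put $d=\min(k'-k,\,r-r')$. Let $\eta$ be a standard cutoff between $B_{r'}$ and $B_r$.

On $E(k',r')$ we have $\psi/G(P)=1-k/t\ge d$. So (8) gives
$$\int_{E(k',r')}(1+|A|)^2\le Cd^{-3}M(k,r).$$
Applying (7) to $(t-k)_+\eta$ gives
$$|E(k',r')|^{(n-1)/n}\le Cd^{-2}M(k,r).$$
By Cauchy–Schwarz,
$$M(k',r')\le Cd^{-4}M(k,r)^{1+\frac1{2(n-1)}} .$$

Fix $\ell\le k_0$ and iterate with levels $\ell(1-2^{-j-1})$ and radii $\frac12+2^{-j-2}$. We obtain $M(\ell,\frac12)=0$, provided $M(\frac\ell2,\frac34)$ is below a positive constant depending on $\ell,n,\Lambda,L$. By (6) and Chebyshev's inequality,
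$$M(\tfrac\ell2,\tfrac34)\le C|E(\tfrac\ell2,\tfrac34)|^{1/2}\le C(\varepsilon/\ell)^{1/2}.$$
So for small $\varepsilon$ we have $G(P)\le C\ell$ in $\Omega\cap B_{1/2}$. Choose $\ell$ with $C\ell\le\sigma$. $\square$

**Corollary 6.** *If $u\in\mathcal S(B_2,Q)$ and $0\in F(u)$, then $\sup_{B_2}u\ge c(n,\Lambda)$.*

*Proof.* By (R1), $|\nabla u|\le C$ in $B_1$. Since $u$ is subharmonic, $\int_{B_1}|\nabla u|^2\le C\sup_{B_2}u^2$. If this is small, Proposition 5 with $G_0$ gives $|P|\le\frac12$ in $\Omega\cap B_{1/2}$. Then $\Gamma\cap B_{1/2}=\emptyset$, so $u$ is harmonic in $B_{1/2}$ outside the removable set $\Sigma$. As $u(0)=0$, it vanishes in $B_{1/2}$, contradicting $0\in F(u)$. $\square$

## 4. Proof of Theorem 2

A *blow-up* of $u$ at $x_0\in F(u)$ is a limit of $u(x_0+r_kx)/(r_kQ(x_0))$ with $r_k\downarrow0$. Call an approximating sequence *normalized* if $Q_j\to1$ in $C^1_{\rm loc}$. By (1) and a diagonal argument, every blow-up of an element of $\overline{\mathcal S}$ has a normalized approximating sequence in $\mathbb R^n$.

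We will use a jump relation. Suppose locally uniformly Lipschitz functions $w_j$ satisfy (2) with $Q_j\to1$ in $C^1_{\rm loc}$. Suppose also that, almost everywhere,
$$\nabla w_j\to\nabla\big(\alpha(x_n)_++\beta(x_n)_-\big),\qquad\mathbf 1_{\{w_j>0\}}\to\mathbf 1_{\{x_n>0\}}+\theta\,\mathbf 1_{\{x_n<0\}}.$$
Passing to the limit in (2) with $X$ parallel to $e_n$ gives
$$\alpha^2-\beta^2=1-\theta.\tag{9}$$

### Convergence

**Lemma 7.** *Let $u_j$ be an approximating sequence for $u\not\equiv0$. Then $F(u_j)\to F(u)$ locally in the Hausdorff sense, and*
$$\nabla u_j\to\nabla u,\qquad\mathbf 1_{\Omega(u_j)}\to\mathbf 1_{\Omega(u)}\qquad\text{a.e.}$$
*Moreover, $u$ is a viscosity solution satisfying (a).*

*Proof.* Clearly $u$ is harmonic in $\Omega(u)$. By Corollary 6 and scaling, limits of points of $F(u_j)$ lie in $F(u)$ and satisfy (a). Conversely, if a ball misses $F(u_j)$ for infinitely many $j$, then $u$ is harmonic in it, so it misses $F(u)$. This proves the Hausdorff convergence and (a).

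By (a) and the Lipschitz bound, $F(u)$ has no Lebesgue density points, so $|F(u)|=0$. Off $F(u)$ the gradients converge by harmonicity.

We claim that $u_j$ eventually vanishes on each compact subset of the interior of $\{u=0\}$. Such sets eventually miss $F(u_j)$. So if the claim fails, there is a component $W$ of this interior and a subsequence that is eventually positive on each compact subset of $W$.

Since $W\ne U$, some ball in $W$ is tangent to $F(u)$ at a point $x_0$. By (R2) and (a), the blow-up at $x_0$ is, after rotation, $\alpha(x_n)_+$ with $\alpha>0$. A diagonal sequence of rescalings of the $u_j$ then satisfies the hypotheses of (9) with $\beta=0$ and $\theta=1$. This gives $\alpha=0$, a contradiction.

The claim gives the convergence of the indicators, and also the local Hausdorff convergence $\overline{\Omega(u_j)}\to\overline{\Omega(u)}$. A test function touching $u$ strictly, from below or from above in $\overline{\Omega(u)}$, therefore touches $u_j$ in the same sense at a nearby point after adding a small constant. Hence both viscosity conditions pass to the limit. $\square$

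### Sheeting

**Proposition 8.** *There is $\varepsilon_0(n)>0$ with the following property. Let $V$ be $(x_n)_+$ or $|x_n|$, and let $u\in\mathcal S(B_2,Q)$ satisfy*
$$\|u-V\|_{L^\infty(B_2)}+\|Q-1\|_{C^1(B_2)}\le\varepsilon\le\varepsilon_0 .$$
*Then in $B_{1/8}$ the set $\Omega(u)$ equals $\{x_n>f^+\}$ in the first case, and $\{x_n>f^+\}\cup\{x_n<f^-\}$ with $f^-\le f^+$ in the second. Here $|f^\pm|\le5\varepsilon$. The functions $f^\pm$, and $u$ on each sheet, obey dimensional $C^{1,\gamma}$ bounds, and $|\nabla u|=Q$ on each graph.*

*Proof.* By Lemma 7, applied to sequences with $\varepsilon\to0$, the integral $\int_{\Omega(u)\cap B_1}G_1(P)$ tends to zero with $\varepsilon$. By Proposition 5, $\Omega(u)\cap B_{1/2}$ is then the disjoint union of open sets $\Omega^\pm$ on which $\pm\partial_nu\ge\frac12$.

An upward vertical segment in $B_{1/2}$ that starts in $\Omega^+$ stays in $\Omega^+$. Since $u\le\varepsilon$ on $\{x_n=0\}$, it follows that $\Omega^+\subset\{x_n\ge-2\varepsilon\}$. Likewise $\Omega^-\subset\{x_n\le2\varepsilon\}$. If $V=(x_n)_+$, then $\Omega^-\cap B_{1/4}=\emptyset$, because moving down by $\frac14$ would reach a point with $x_n<0$ and $u\ge\frac18$.

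The Lipschitz function $w=u\mathbf 1_{\Omega^+}$ therefore satisfies
$$(x_n-5\varepsilon)_+\le w\le(x_n+5\varepsilon)_+\qquad\text{in }B_{1/2}.$$
It is a supersolution, since a test function touching it from below at a point of $\overline{\Omega^+}$ also touches $u$.

To see that it is a subsolution, let $\varphi$ touch $w$ from above in $\overline{\Omega^+}$ at $x_0\in F(w)$. Since $w(x_0+se_n)\ge s/2$ for small $s>0$, we have $\nabla\varphi(x_0)\neq0$. So $\{w=0\}$ contains a tangent ball, and (R2) holds with $0<\alpha\le|\nabla\varphi(x_0)|$. The function $w$ is classical outside $\Sigma(u)$, so it satisfies (2). Applying (9) to its blow-up sequence, with $\beta=\theta=0$, gives $\alpha=Q(x_0)$. Thus $|\nabla\varphi(x_0)|\ge Q(x_0)$.

Now apply (R3) to $w$ and, when $V=|x_n|$, to $u\mathbf 1_{\Omega^-}$. The graphs are ordered because $\Omega^\pm$ are disjoint. $\square$

By Arzelà–Ascoli, the conclusion passes to limits. For $u\in\overline{\mathcal S}$ this has two consequences.

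- A free boundary point is simple or double exactly when some blow-up there is a rotation of $(x_n)_+$ or $|x_n|$. The set $\operatorname{Sing}(u)$ is relatively closed.
- If a blow-up sequence $u^k$ converges to $u^0$, and $x_k\in\operatorname{Sing}(u^k)$ converges to $x$, then $x\in\operatorname{Sing}(u^0)$.

For the second statement, $x\in F(u^0)$ by (a). If $x$ were simple or double, Proposition 8 would apply, in a fixed small ball about $x$, to the approximations of $u^k$ for large $k$. Then $x_k$ would not be singular.

### Cones

Blow-ups are one-homogeneous, by Weiss's argument [W]. Indeed, by (2) and Lemma 7,
$$\Big|\int_{\Omega(u)}(|\nabla u|^2+Q^2)\operatorname{div}X-2\nabla u\cdot DX\,\nabla u\Big|\le2\Lambda^2\int|X| .$$
Suppose $0\in F(u)$, and test with radial cutoffs of $X=x$. The bounded function
$$W(r)=r^{-n}\int_{B_r\cap\Omega(u)}(|\nabla u|^2+Q^2)-r^{-n-1}\int_{\partial B_r}u^2$$
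then satisfies $W'(r)\ge2r^{-n-2}\int_{\partial B_r}(x\cdot\nabla u-u)^2-C$. So $|x|^{-n-2}(x\cdot\nabla u-u)^2$ is integrable near $0$. This integral is scale invariant, and homogeneity of blow-ups follows.

**Lemma 9.** *Let $u\not\equiv0$ be one-homogeneous, with a normalized approximating sequence $u_j$ in $\mathbb R^n$. Suppose that $\operatorname{Sing}(u)$ is a linear subspace $T$ along which $u$ is invariant. Then $m=n-\dim T\ge7$.*

*Proof.* **Case $m=1$.** After rotation, $u=\alpha(x_n)_++\beta(x_n)_-$ with $\alpha>0$. By (9) and Lemma 7, either $u=(x_n)_+$ or $u=\alpha|x_n|$.

In the second case, fix $0\le\eta\in C_c^\infty(B_{1/2})$ with $\eta(0)>0$. Apply (7) for $u_j$ to $f=(|P_j|^2-\alpha^2)^2\eta$. By (6) and Lemma 7,
$$(1-\alpha^2)^2\int_{\Gamma_j}\eta\le C\int_{\Omega(u_j)\cap B_{1/2}}\big||P_j|^2-\alpha^2\big|\,(1+|D^2u_j|)\longrightarrow0 .$$
On the other hand,
$$\int_{\Gamma_j}Q_j\eta=-\int\nabla u_j\cdot\nabla\eta\longrightarrow2\alpha\int_{\{x_n=0\}}\eta>0.$$
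So $\alpha=1$. In both cases $u$ has no singular points, a contradiction.

**Case $2\le m\le6$.** Write $u(y,z)=w(y)$ with $y\in\mathbb R^m$ and $z\in T$. The function $|\nabla w|^2$ is subharmonic and zero-homogeneous in $\Omega(w)$, and tends to $1$ at nonzero boundary points. By the strong maximum principle, $|\nabla w|\le1$.

We first exclude double points. At such a point, take coordinates in which both graphs are horizontal. Differentiating $w=0$ twice along each graph and using $\Delta w=0$, we find that the inner normal derivative of $|\nabla w|$ is $\Delta f^+$ on the upper sheet and $-\Delta f^-$ on the lower sheet. Hence $\Delta f^+\le0\le\Delta f^-$.

Since $f^+-f^-$ has a minimum at this point, both Laplacians vanish. By Hopf's lemma, $|\nabla w|\equiv1$ on both sheets, so $w$ is linear on each. Analytic continuation gives $w=|y\cdot e|$, which has no singular point. Thus all free boundary points off $T$ are simple.

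Next we prove stability. Let $X\in C_c^\infty(\mathbb R^n\setminus T;\mathbb R^n)$. By Lemma 7 and Proposition 8, $\Sigma(u_j)$ misses the support of $X$ for large $j$. So the right side of (4) is nonnegative for $u_j$.

Write $\operatorname{div}(Q_j^2X)=\operatorname{div}X+\omega_j$, where $\omega_j\to0$ uniformly. By (7) the areas of $\Gamma_j$ are locally bounded, so
$$\int_{\Omega(u_j)}\operatorname{div}(\omega_jX)=-\int_{\Gamma_j}\omega_j\,X\cdot\nu\longrightarrow0 .$$
The other terms of (4) converge by Lemma 7. Hence $\mathcal I_u(X\cdot\nabla u)\ge0$.

Since $x\cdot\nabla u=u$, the gradient does not vanish in $\Omega(u)$. Given $\phi\in C_c^\infty(\mathbb R^n\setminus T)$, we may therefore let $X$ be a smooth extension of $\phi\nabla u/|\nabla u|^2$. This gives $\mathcal I_u(\phi)\ge0$. Taking $\phi=\phi_1(y)\phi_2(z/R)$ and letting $R\to\infty$ shows that $w$ is stable away from $0$. By (R5), $w=(y\cdot e)_+$, again a contradiction. $\square$

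### Dimension reduction

We conclude by Federer's argument. Suppose $\mathcal H^s(\operatorname{Sing}u)>0$ for some $s\ge0$. Blow up at a point of positive upper $\mathcal H^s_\infty$-density. Since singular points persist in the limit, we obtain a cone whose singular set has positive $\mathcal H^s$-measure and contains its subspace $T$ of translation invariance.

While $\dim T<s$, repeat this at a density point outside $T$. Afterwards, as long as there is a singular point outside $T$, blow up there. Each step increases $\dim T$. We end with a cone as in Lemma 9 with $\dim T\ge s$. Thus $s\le n-7$.

Finally, let $n=7$ and suppose singular points $x_k\neq x_0$ converge to $x_0\in U$. Blowing up at the scales $|x_k-x_0|$ gives a cone with a singular ray, contradicting the dimension bound. Together with Lemma 7, this proves Theorem 2. $\square$

## 5. Proof of Theorem 3

We need a form of Caffarelli's comparison at a free boundary point.

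**Lemma 10.** *Near $0$, let $w_1\le w_2$ be a subsolution and a supersolution, with positive continuous coefficients $Q_1$ and $Q_2$ respectively. Suppose $0\in\overline{\Omega(w_1)}$ and $w_2(0)=0$. Suppose there are disjoint open balls $B^\pm$, tangent at $0$, such that near $0$ we have $w_1=0$ in $B^-$ and $w_2>0$ in $B^+$. Then $Q_1(0)\le Q_2(0)$.*

*Proof.* Let $e$ be the inner normal of $B^+$ at $0$. Let $h_\rho$ be harmonic in $B_\rho\setminus\overline{B^-}$ with boundary values $w_1$. Fix a small $\rho_0$. For $\rho\le\rho_0/2$,
$$w_1\le h_\rho\le h_{\rho_0}\le C\operatorname{dist}(\cdot,B^-).$$
In particular $h_\rho\le C\rho$, and $h_\rho\le C_1\rho^2$ on $\partial B^+\cap\overline{B_\rho}$.

Let $\tilde h_\rho$ be harmonic in $B_\rho\cap B^+$ with boundary values $(h_\rho-C_1\rho^2)_+$. Then $\tilde h_\rho\le w_2$ and $0\le h_\rho-\tilde h_\rho\le C_1\rho^2$.

The functions $h_\rho$ and $\tilde h_\rho$ vanish on $\partial B^-$ and $\partial B^+$ respectively. In $B_{\rho/2}$ they are smooth up to these spheres, with second derivatives at most $C/\rho$. Comparing their values at $\rho^{3/2}e$ gives
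$$|\partial_eh_\rho(0)-\partial_e\tilde h_\rho(0)|\le C\rho^{1/2}.$$

Extend both functions smoothly across the spheres. Let $d_\pm$ be the signed distance to $\partial B^\pm$ with $\nabla d_\pm(0)=e$. For small $s>0$, the function $h_\rho+sd_--d_-^2$ touches $w_1$ from above in $\overline{\Omega(w_1)}$ at $0$ and has negative Laplacian there. Letting $s\to0$ gives $\partial_eh_\rho(0)\ge Q_1(0)$.

In particular $\partial_e\tilde h_\rho(0)>0$ for small $\rho$. So $\tilde h_\rho-sd_++d_+^2$ touches $w_2$ from below at $0$ and has positive Laplacian there. Hence $\partial_e\tilde h_\rho(0)\le Q_2(0)$. Let $\rho\to0$. $\square$

**Step 1: an obstacle problem.** Put $\tau=3\Lambda^2\delta$. For $x\in\overline D$ and $|x-y|\le\delta$,
$$(1-\tau)Q(y)<Q_\delta(x)<(1+\tau)Q(y).\tag{10}$$
On $\overline D$ define
$$\underline w(x)=(1+\tau)\max_{\overline{B_\delta(x)}}\underline u,\qquad\overline w(x)=(1-\tau)\min_{\overline{B_\delta(x)}}\overline u,$$
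and let $K=\{x\in\overline D:\operatorname{dist}(x,\Omega(\underline u))\le\delta\}$. The function $\underline w$ is subharmonic and vanishes off $K$. The function $\overline w$ is superharmonic where it is positive.

Since $\underline u\prec\overline u$, for small $\delta$ there is $\sigma>0$ with $\overline w-\underline w\ge4\sigma$ on $K$. Choose a smooth $f$ with $|f-\overline w|\le\sigma$, and put $v_0=(f-2\sigma)_+$. Then
$$v_0\ge\underline w+\sigma\ \text{ on }K,\qquad v_0\le(\overline w-\sigma)_+\ \text{ on }\overline D.\tag{11}$$
By the direct method, there is a minimizer $v$ of $J$, with coefficient $Q_\delta$, among functions in $v_0+H_0^1(D)$ lying between $\underline w$ and $\overline w$.

**Step 2: $v$ is continuous.** Let $B_r\Subset D$, and let $0\le\eta\le1$ be a cutoff in $B_r$. For $k\ge\sup_{B_r}\underline w$, the competitor $v-\eta^2(v-k)_+$ gives
$$\int\eta^2|\nabla(v-k)_+|^2\le4\int(v-k)_+^2|\nabla\eta|^2+\Lambda^2|\{v>k\}\cap\operatorname{supp}\eta|.$$
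The analogous inequality for $(k-v)_+$ holds when $k\le\inf_{B_r}\overline w$.

Suppose $\operatorname{osc}_{B_r}v\ge2\max(\operatorname{osc}_{B_r}\underline w,\operatorname{osc}_{B_r}\overline w)$. Then the first inequality holds for all levels above the midpoint of the essential range of $v$, and the second for all levels below it. These are the levels used in De Giorgi's oscillation lemma [G, Ch. 7], which gives
$$\operatorname{osc}_{B_{r/4}}v\le\vartheta\operatorname{osc}_{B_r}v+Cr$$
with a fixed $\vartheta<1$. Otherwise $\operatorname{osc}_{B_r}v$ is controlled by the oscillations of the continuous obstacles. Iterating these alternatives proves continuity.

**Step 3: viscosity inequalities.** We claim that $v$ is a supersolution in $\{v<\overline w\}$ and a subsolution in $\{v>\underline w\}\cup(D\setminus K)$.

Suppose $\varphi$ touches $v$ strictly from below and violates the supersolution condition. In a small ball, $\Delta\varphi>0$, and either $\varphi>0$ or $|\nabla\varphi|>Q_\delta$. For small $s>0$, replacing $v$ there by $z=\max(v,\varphi+s)$ is admissible. With $\xi=z-v\not\equiv0$,
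$$J(v)-J(z)=\int|\nabla\xi|^2+2\int\xi\Delta\varphi-\int_{\{\xi>0,\,v=0\}}Q_\delta^2>0,$$
because $|\nabla\xi|=|\nabla\varphi|>Q_\delta$ a.e. on the last set. This contradicts minimality.

Suppose instead that $\varphi$ touches strictly from above in $\overline{\Omega(v)}$ and violates the subsolution condition. Use $z=\min(v,(\varphi-s)_+)$ in a small ball. Then $\xi=v-z$ is nonzero and compactly supported, with $0\le\xi\le s$, so $z$ is admissible. Almost everywhere,
$$|\nabla v|^2-|\nabla\varphi|^2\ge2\nabla\varphi\cdot\nabla\xi\ \text{ on }\{v>z>0\},\qquad|\nabla v|^2+Q_\delta^2\ge2\nabla\varphi\cdot\nabla\xi\ \text{ on }\{v>z=0\}.$$
Thus $J(v)-J(z)\ge-2\int\xi\Delta\varphi>0$, again a contradiction.

**Step 4: $v>\underline w$ on $K\cap D$.** Suppose $x_0\in K\cap D$ and $v(x_0)=\underline w(x_0)$. Then $v(x_0)<\overline w(x_0)$, so $v$ is a supersolution near $x_0$.

If $v(x_0)=0$, then $\underline u=0$ on $B_\delta(x_0)$, and there is $y_0\in\overline{\Omega(\underline u)}$ with $|y_0-x_0|=\delta$. Apply Lemma 10 at $x_0$ with
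$$w_1=(1+\tau)\underline u(\cdot+y_0-x_0),\quad w_2=v,\quad B^-=B_\delta(2x_0-y_0),\quad B^+=B_\delta(y_0).$$
It gives $(1+\tau)Q(y_0)\le Q_\delta(x_0)$, contradicting (10).

So $v(x_0)>0$, and the strong maximum principle gives $v=\underline w$ near $x_0$. The contact set in $K\cap D$ is therefore open and closed in $D$. It is not all of $D$, by (11) and $v-v_0\in H_0^1(D)$. Hence it is empty. In particular $\underline u\prec v$, and $v$ is a subsolution throughout $D$.

**Step 5: $v\prec\overline w$.** Suppose $x_0\in\overline{\Omega(v)}\cap D$ and $v(x_0)=\overline w(x_0)$.

If $v(x_0)=0$, then $\overline u(y_0)=0$ for some $y_0\in\overline{B_\delta(x_0)}$. Since $\overline w>0$ at points arbitrarily close to $x_0$, we have $\overline u>0$ in $B_\delta(x_0)$. So $|y_0-x_0|=\delta$. Lemma 10 with
$$w_1=v,\quad w_2=(1-\tau)\overline u(\cdot+y_0-x_0),\quad B^-=B_\delta(y_0),\quad B^+=B_\delta(2x_0-y_0)$$
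contradicts (10).

So $v(x_0)>0$, and this contact set is also open and closed. If it were all of $D$, then (11) would give $v-v_0\ge\min(v,\sigma)$. The positive subharmonic function $v=\overline w\in C(\overline D)$ would then vanish on $\partial D$, which is impossible. Hence $v\prec\overline w$. By Step 3, $v$ is a solution in $D$.

**Step 6: $v\in\mathcal S(D,Q_\delta)$.** Let $x_0\in F(v)$. Steps 4 and 5 give $x_0\notin K$ and $\overline w(x_0)>0$. So in a small ball $B$ about $x_0$ we have $\underline w=0$ and $\sup_Bv<\inf_B\overline w$.

Truncating any competitor in $B$ to the range $[0,\sup_Bv]$ makes it admissible without increasing its energy. Thus $v$ is an unconstrained minimizer in $B$, and (R4) gives $\mathcal H^{n-2}(\Sigma(v))=0$.

The strict inequalities in Steps 4 and 5 are uniform on compact sets. Hence every variation $(v+t\zeta)\circ\Phi_t^{-1}$ from Section 2 is admissible for small $|t|$, whatever the size of its support. By (3), $v$ is stable in all of $D$. $\square$

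## 6. Proof of Theorem 1

Apply Theorem 3 on an exhaustion of $U$ with $\delta\to0$, and use (R1). This gives:

> $(\ast)$ Between a subsolution and a supersolution with $\underline u\prec\overline u$ lies an element of $\overline{\mathcal S}(U,Q)$. It has an approximating sequence with $\underline u\prec u_j$.

We also need the following observation.

> $(\ast\ast)$ If $u$ has an approximating sequence with $u\prec u_j$, then $u$ has no double points.

To prove it, rotate and rescale at a double point so that $u$ is close to $|x_n|$ and $\overline{\Omega(u)}$ contains the vertical diameter of $B_1$. Then $u_j>0$ on that diameter. But for large $j$, Proposition 8 gives $u_j(0,f_j^+(0))=0$, a contradiction.

**The smallest supersolution.** The function $g_+$ is a subsolution. Using $g$ as a test function shows that every supersolution $w\ge g_+$ satisfies $g_+\prec w$. Minima of two supersolutions are supersolutions, so by Lindelöf's theorem there are competitors $w_j\downarrow u$.

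By $(\ast)$, choose $v_j\in\overline{\mathcal S}$ with $g_+\le v_j\le w_j$. By Theorem 2, $v_j$ is itself a competitor, so $u\le v_j\le w_j$. Hence $u\in\overline{\mathcal S}$, and Theorem 2 gives (a) and (b).

**The largest subsolution.** Symmetrically, $g_+$ is a supersolution, and every subsolution $w\le g_+$ satisfies $w\prec g_+$. Take competitors $w_j\uparrow u$, and $v_j\in\overline{\mathcal S}$ with $w_j\le v_j\le g_+$. Then $w_j\le v_j\le u$, so $u\in\overline{\mathcal S}$. This gives (a) and (b).

In particular $u$ is a subsolution, so $u\prec g_+$. Apply $(\ast)$ to this pair. By maximality, the resulting solution is $u$. Now $(\ast\ast)$ gives (c).

**Caffarelli's minimal solution.** We may assume $F(u)\ne\emptyset$. We claim that $u\prec w$ for each $w\in\mathcal F$.

If $w(x_0)=0$ at some $x_0\in F(u)$, then $x_0\in F(w)$. The alternative $w=o(|x-x_0|)$ contradicts the linear growth of $u\le w$. The other alternative gives a tangent ball in $\{u=0\}$ and slope less than $Q(x_0)$, which is also impossible.

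So contact in $\overline{\Omega(u)}$ can occur only in $\Omega(u)$. By the strong maximum principle, the contact set is open and closed in $U$. It misses $F(u)$, so it is empty. This proves the claim.

By Lindelöf's theorem there are finite minima $w_j$ of members of $\mathcal F$ with $w_j\downarrow u$. The convergence is locally uniform by Dini's theorem. Theorem 3, applied to $u\prec w_j$ on an exhaustion $D_j$ with $\delta_j\to0$, gives
$$u_j\in\mathcal S(D_j,Q_{\delta_j}),\qquad u\prec u_j\le w_j.$$
This is an approximating sequence for $u$. Theorem 2 and $(\ast\ast)$ give (a), (b) and (c). $\square$

## References

- [AFS] F. Abedin, W. M. Feldman, K. Stinson, *Variational properties of Perron's extremal solutions in the Bernoulli one-phase problem*, arXiv:2609.14981.
- [AC] H. W. Alt, L. A. Caffarelli, *Existence and regularity for a minimum problem with free boundary*, J. Reine Angew. Math. 325 (1981).
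- [B] C. Bellettini, *Extensions of Schoen–Simon–Yau and Schoen–Simon theorems via iteration à la De Giorgi*, Invent. Math. 240 (2025).
- [C] L. A. Caffarelli, *A Harnack inequality approach to the regularity of free boundaries, III*, Ann. Scuola Norm. Sup. Pisa 15 (1988).
- [CJK] L. A. Caffarelli, D. Jerison, C. Kenig, *Global energy minimizers for free boundary problems and full regularity in three dimensions*, Contemp. Math. 350 (2004).
- [CS] L. A. Caffarelli, S. Salsa, *A Geometric Approach to Free Boundary Problems*, AMS, 2005.
- [CFFS] H. Chan, X. Fernández-Real, A. Figalli, J. Serra, *Global stable solutions to the free boundary Allen–Cahn and Bernoulli problems in 3D are one-dimensional*, arXiv:2503.21245.
- [D] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011).
- [DJ] D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009).
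- [F] X. Fernández-Real, *Overview and recent progress on the classical Bernoulli free boundary problem*, arXiv:2611.26636.
- [FS] X. Fernández-Real, J. Serra, *The stability conjecture for the Bernoulli problem in dimension four*, arXiv:2609.05669.
- [G] E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.
- [JS] D. Jerison, O. Savin, *Some remarks on stability of cones for the one-phase free boundary problem*, Geom. Funct. Anal. 25 (2015).
- [K] N. Kamburov, *Nondegeneracy and stability in the limit of a one-phase singular perturbation problem*, arXiv preprint, February 2023.
- [KW] N. Kamburov, K. Wang, *Nondegeneracy for stable solutions to the one-phase free boundary problem*, arXiv:2207.12740.
- [KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).
- [LZ] Z. Long, J. Zhou, *Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem*, arXiv:2611.22799.
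- [OAI] OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint, September 2026, github.com/openai/math.
- [O] B. Orcan-Ekmekci, *About the geometry and regularity of largest subsolutions for a free boundary problem in $\mathbb R^2$: elliptic case*, arXiv:1101.2928.
- [SS] R. Schoen, L. Simon, *Regularity of stable minimal hypersurfaces*, Comm. Pure Appl. Math. 34 (1981).
- [SZ] P. Sternberg, K. Zumbrun, *Connectivity of phase boundaries in strictly convex domains*, Arch. Rational Mech. Anal. 141 (1998).
- [WZ] G. Wang, X. Zhang, *Regularity of stable capillary minimal hypersurfaces*, preprint.
- [W] G. S. Weiss, *Partial regularity for a minimum problem with free boundary*, J. Geom. Anal. 9 (1999).
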